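\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=28mm]{geometry}
\usepackage[hidelinks]{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\ctd}{\overline{td}}
\DeclareMathOperator{\rk}{rk}
\newcommand{\cchi}{\chi_{\star}}
\newcommand{\dchi}{\chi_{\Delta}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\wI}{\mathsf{I}}
\newcommand{\wP}{\mathsf{P}}
\newcommand{\St}[1]{S\langle #1\rangle}

\begin{document}

\noindent{\Large\bfseries The Clustered Chromatic Number of a Minor-Closed Class}

\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\noindent\emph{Abstract.} We determine, for every minor-closed class of graphs, the least number of colours needed to colour its members with monochromatic components of bounded size. The answer is the one conjectured by Norin, Scott, Seymour and Wood. In particular, if $H$ has connected tree-depth $h$, then $H$-minor-free graphs are $(2h-2)$-colourable with bounded clustering. This is best possible for every $h$, and improves the bound $3h-3$ due to Liu. The proof does not use the Graph Minor Structure Theorem.

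\bigskip
\hrule

\section{Introduction}

A vertex-colouring of a graph has \emph{clustering} $c$ if no connected monochromatic subgraph has more than $c$ vertices. For a graph class $\MM$, the \emph{clustered chromatic number} $\cchi(\MM)$ is the least $k$ for which all graphs in $\MM$ have $k$-colourings with a common bound on the clustering. Bounding the maximum degree of monochromatic subgraphs instead gives the \emph{defective chromatic number} $\dchi(\MM)$. Graphs are finite and simple. A \emph{minor-closed} class is closed under taking minors, contains $K_1$, and omits some graph. We write $\MM_H$ for the class of graphs with no $H$ minor.

Let $C\langle h,s\rangle$ be obtained from the complete $s$-ary rooted tree with $h$ levels by joining each vertex to all its ancestors. The \emph{connected tree-depth} $\ctd(H)$ is the least $h$ such that $H$ is a subgraph of $C\langle h,s\rangle$ for some $s$. Norin, Scott, Seymour and Wood~\cite{NSSW} proved that
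$$\ctd(H)-1\leq\cchi(\MM_H)\leq 2^{\ctd(H)+1}-4 .$$
They conjectured that the upper bound can be lowered to $2\ctd(H)-2$ \cite[Conjecture~4]{NSSW}, proved this when $\ctd(H)=3$, and showed that $H=C\langle h,3\rangle$ needs $2h-2$ colours. Norin, Scott and Wood~\cite{NSW} obtained the conjectured bound for classes of bounded pathwidth. Liu~\cite{Liu} then proved that $\dchi(\MM_H)=\ctd(H)-1$, as conjectured by Ossona de Mendez, Oum and Wood~\cite{OOW}. Liu's theorem gives the bound $2\ctd(H)-2$ for planar $H$. Combined with a result of Liu and Oum~\cite{LO}, it also gives $\cchi(\MM_H)\leq 3\ctd(H)-3$, which is the best previous bound for general $H$. We prove the conjecture.

\begin{thm}\label{TreeDepth}
For every graph $H$,
$$\cchi(\MM_H)\leq 2\ctd(H)-2.$$
\end{thm}

Tree-depth alone does not determine $\cchi(\MM_H)$, and Theorem~\ref{TreeDepth} is a consequence of an exact formula. To state it, consider \emph{words} in the two letters $\wI$ and $\wP$. The \emph{rank} $\rk(W)$ of a word $W$ is the number of letters $\wI$ plus twice the number of letters $\wP$. For $s\geq1$, define the \emph{standard example} $\St{W,s}$ recursively:
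\begin{itemize}
\item If $W$ is empty, then $\St{W,s}$ has no vertices.
\item $\St{\wI W,s}$ consists of one vertex complete to $s$ disjoint copies of $\St{W,s}$.
\item $\St{\wP W,s}$ consists of a path with $s$ edges and, for each of these edges, $s$ new copies of $\St{W,s}$ complete to both its ends.
\end{itemize}
Thus $\St{\wP,s}$ is a path, $\St{\wI\wI,s}$ is a star, and $\St{\wI^h,s}=C\langle h,s\rangle$. The clique number of $\St{W,s}$ is $\rk(W)$. The following is our main result.

\begin{thm}\label{Main}
For every minor-closed class $\MM$,
$$\cchi(\MM)=\max\{\rk(W):\St{W,s}\in\MM\text{ for all }s\geq1\}.$$
\end{thm}

In different notation, this is the general conjecture of Norin et al.~\cite[Conjecture~30]{NSSW}; see Section~\ref{Standard}. They proved the characterisation of the classes with $\cchi\leq2$, and the formula was also known for classes of bounded tree-depth~\cite{NSW}. Theorem~\ref{Main} implies that $\cchi(\MM)\leq2\dchi(\MM)$ for every minor-closed class. It also contains the Clustered Hadwiger Theorem, $\cchi(\MM_{K_t})=t-1$, which was announced by Dvo\v{r}\'ak and Norin~\cite{DN} and proved by Dujmovi\'c, Esperet, Morin and Wood~\cite{DEMW} using the Graph Minor Structure Theorem. The only results we assume are Menger's Theorem, the Sunflower Lemma, and the fact that graphs excluding a minor have bounded average degree.

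The proof deletes some sets of bounded size, colours the rest of the graph by induction, and extends the colouring. In this respect it resembles the island method~\cite{EO,DN}. As in Liu's proof~\cite{Liu}, the deleted sets leave behind labelled cliques, which record the minors they contained and restrict the colouring. Section~\ref{Regions} finds the sets to delete, using the vertex weights of Kelner, Lee, Price and Teng~\cite{KLPT}. Section~\ref{Decorated} gives the induction. The main new ingredient, in Section~\ref{Recolouring}, is a way to recolour around a deleted set so that no monochromatic path reaches it from far away.

\section{Standard Examples}\label{Standard}

Part (b) of the next lemma is the lower bound argument from~\cite{NSSW}.

\begin{lem}\label{Basic}
Let $W$ be a word and let $s\geq1$.
\begin{enumerate}
\item[(a)] If $s'\leq s$, and $W'$ arises from $W$ by deleting letters and changing letters $\wP$ to $\wI$, then $\St{W',s'}$ is a subgraph of $\St{W,s}$.
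\item[(b)] If $s\geq2c$, then every colouring of $\St{W,s}$ with clustering $c$ uses at least $\rk(W)$ colours.
\item[(c)] If $W$ is non-empty and $\mathsf L$ is a letter, then $\St{W\mathsf L,s}$ is obtained from $\St{W,s}$ by adding, for each clique of size $\rk(W)$, $s$ copies of $\St{\mathsf L,s}$ complete to that clique.
\end{enumerate}
\end{lem}

\begin{proof}
Use induction on the number of letters. Parts (a) and (c) follow directly from the definition. For (b), in $\St{\wI W,s}$ at most $c-1$ copies of $\St{W,s}$ contain the colour of the dominant vertex, so some copy avoids it. In $\St{\wP W,s}$, some edge of the path has ends of different colours. At most $2c-2$ of the copies attached to this edge contain either colour, so some copy avoids both.
\end{proof}

Fix integers $k,s\geq1$. Call a graph \emph{admissible} if it has no minor $\St{W,s}$ with $\rk(W)>k$. Sections~\ref{Regions}--\ref{Recolouring} prove the following.

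\begin{thm}\label{Upper}
There is an integer $c=c(k,s)$ such that every admissible graph is $k$-colourable with clustering $c$.
\end{thm}

\begin{proof}[Proof of Theorems~\ref{TreeDepth} and~\ref{Main}, assuming Theorem~\ref{Upper}]
Let $k$ be the maximum in Theorem~\ref{Main}. It is finite because $\MM$ omits a complete graph. Lemma~\ref{Basic}(b) gives $\cchi(\MM)\geq k$. There are finitely many words of rank $k+1$, so by Lemma~\ref{Basic}(a) there is an $s$ for which every graph in $\MM$ is admissible. Hence $\cchi(\MM)\leq k$.

Now let $h:=\ctd(H)$. The case $h=1$ is trivial. A word $W$ of rank at least $2h-1$ has at least $h$ letters. So $\St{W,s}$ contains $C\langle h,s\rangle$, which contains $H$ when $s$ is large. Thus Theorem~\ref{Main} implies Theorem~\ref{TreeDepth}.
\end{proof}

Similarly, a word attaining the maximum in Theorem~\ref{Main} has $h\geq\cchi(\MM)/2$ letters. Then $\MM$ contains $C\langle h,s\rangle$ for all $s$, which forces $\dchi(\MM)\geq h$ (see~\cite{OOW}). Thus $\cchi(\MM)\leq2\dchi(\MM)$.

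We now compare Theorem~\ref{Main} with the formulation in~\cite{NSSW}, which reads $\cchi(\MM)=\min\{k:\MM\cap\XX_{k,c}=\emptyset\text{ for some }c\}$. Here $\XX_{1,c}=\{P_{c+1},K_{1,c}\}$, and a graph in $\XX_{k,c}$ is formed in one of three ways: by adding a dominant vertex to $c$ copies of a graph in $\XX_{k-1,c}$; by adding a stable set complete to each $k$-clique of a graph in $\XX_{k-1,c}$; or by adding a path complete to each $(k-1)$-clique of a graph in $\XX_{k-2,c}$. The sizes of these stable sets and paths depend only on $k$ and $c$. The inequality $\geq$ is proved in~\cite{NSSW}. For the converse, it suffices by Theorem~\ref{Main} to show that if $\rk(W)=k+1\geq2$ and $s$ is large, then $\St{W,s}$ contains a graph in $\XX_{k,c}$. This is clear for the words $\wP$, $\wI\wI$ and $\wI\wP$. Every other such word is a word of rank at least $2$ followed by one letter, so the claim follows by induction from Lemma~\ref{Basic}(c).

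\paragraph{Conventions.} From now on, $k$ and $s$ are fixed and $t:=|V(\St{\wI^{k+1},s})|\geq2$. Admissible graphs are $K_t$-minor-free. By a theorem of Mader~\cite{Mader}, there is an integer $d\geq1$ such that every $K_{t^2}$-minor-free graph $G$ has at most $d\,|V(G)|$ edges. A set of vertices is \emph{connected} if it induces a connected subgraph. A \emph{model} of a graph $F$ consists of disjoint connected \emph{branch sets}, one for each vertex of $F$, that are adjacent whenever the corresponding vertices are.

\section{Finding Regions}\label{Regions}

A \emph{weighting} of $G$ is a function $\omega:V(G)\to\mathbb R_{\geq0}$, and $\|\omega\|$ is its Euclidean norm. The \emph{weight} of a path is the sum of the weights of all its vertices, including its ends. Let $B(x,r)$ be the set of vertices joined to $x$ by a path of weight less than $r$.

For $A\subseteq V(G)$, an \emph{$(\eta,C)$-region over $A$} is a triple $(Y,x,\omega)$ such that:
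\begin{itemize}
\item $x\in Y\subseteq V(G)\setminus A$;
\item $\omega$ is a weighting with $\|\omega\|^2\leq C$ and $\omega(v)\leq\eta$ for all $v$;
\item every path in $G-A$ from $x$ to a vertex outside $Y$ has weight at least $1$.
\end{itemize}
The aim of this section is to find many regions over one small set $A$, with $\eta$ arbitrarily small and $C$ independent of $\eta$.

The first lemma is a variant of a theorem of Kelner et al.~\cite{KLPT}, and we use their method, which goes back to Biswal, Lee and Rao~\cite{BLR}. The step from non-crossing paths to a clique minor is the almost-embedding argument of~\cite{KL}; see also~\cite{KS}. Put $\beta:=4d+2$ and $C_0:=16\beta^3$.

\begin{lem}\label{Spread}
For every integer $M\geq\beta$, every $K_t$-minor-free graph $G$ with $n\geq1$ vertices has a weighting $\omega$ with $\|\omega\|^2\leq C_0n/M$, such that $|B(x,4)|\leq M$ for at least $n/2$ vertices $x$.
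\end{lem}

\begin{proof}
A \emph{routing} consists of a set of at least $n/2$ vertices and, for each vertex $x$ in this set, $M$ directed paths from $x$ to $M$ distinct other vertices. Its \emph{congestion vector} counts the paths containing each vertex. If there is no routing, take $\omega=0$. Otherwise, let $\psi$ be the point of least norm in the convex hull of the congestion vectors. We claim that
\begin{equation}\label{Congestion}
\|\psi\|^2\geq nM^3/\beta^3.
\end{equation}
Given this, let $\omega:=4nM\psi/\|\psi\|^2$, so that $\|\omega\|^2\leq C_0n/M$. Every congestion vector $\psi'$ satisfies $\langle\psi,\psi'\rangle\geq\|\psi\|^2$. So the paths of any routing have total weight at least $4nM$, and one of them has weight at least $4$. Hence fewer than $n/2$ vertices $x$ have $|B(x,4)|>M$, as required.

To prove \eqref{Congestion}, write $\psi$ as the expected congestion vector of a random routing, and let $f(Q)$ be the probability that this routing contains the path $Q$. Then $\sum_Qf(Q)\geq nM/2$, and the paths with a given ordered pair of ends contribute at most $1$ to this sum. Select each vertex independently with probability $\rho:=\beta/M$. Independently for each ordered pair of selected vertices, choose at most one path with those ends, choosing $Q$ with probability $f(Q)$. The expected number of chosen paths is at least $\rho^2nM/2=(2d+1)\rho n$.

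A \emph{crossing} is a pair of chosen paths that intersect and have four distinct ends. The expected number of crossings is at most $\rho^4\|\psi\|^2$. Delete one path from each crossing, and then keep at most one path for each unordered pair of ends. The surviving paths are the edges of a graph $F$ on the selected vertices, and disjoint edges of $F$ correspond to disjoint paths of $G$.

Suppose that $F$ has a model $(X_{ij}:1\leq i,j\leq t)$ of $K_{t^2}$. Let $G_i$ be the union of the paths corresponding to the edges of $F[X_{i1}\cup\dots\cup X_{it}]$. Then $G_1,\dots,G_t$ are disjoint and connected. For $i<j$, let $Q_{ij}$ be the path corresponding to an edge between $X_{ij}$ and $X_{ji}$. These paths are pairwise disjoint, and $Q_{ij}$ meets $G_i$ and $G_j$ and no other $G_l$. This gives a $K_t$ minor in $G$, a contradiction. So $|E(F)|\leq d\,|V(F)|$. Taking expectations, $(2d+1)\rho n-\rho^4\|\psi\|^2\leq2d\rho n$, which is \eqref{Congestion}.
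\end{proof}

Put $C:=8C_0+d+16dC_0$.

\begin{lem}\label{OneScale}
For every integer $M\geq16C_0$, every $K_t$-minor-free graph $G$ with $n\geq1$ vertices has a weighting $\omega$ with $\|\omega\|^2\leq C_0n/M$ and a set $V'$ of at least $n/4$ vertices with the following properties. For each $x\in V'$ there is a set $B_x\ni x$ and a weighting $\omega_x\leq\min\{\omega,1\}$, such that:
\begin{enumerate}
\item[(a)] $|B_x|\leq M$, and every vertex is in at most $M$ of the sets $B_x$;
\item[(b)] $\|\omega_x\|^2\leq C$, and every path from $x$ to $V(G)\setminus B_x$ has $\omega_x$-weight at least $1$.
\end{enumerate}
\end{lem}

\begin{proof}
Take $\omega$ from Lemma~\ref{Spread}. Let $H:=\{v:\omega(v)\geq1\}$, so $|H|\leq C_0n/M\leq n/16$. Let $V_0$ be the set of $x\notin H$ with $|B(x,4)|\leq M$. For $x\in V_0$, let $B_x:=B(x,1)$, which is connected and disjoint from $H$. Let $\omega_x$ equal $\min\{\omega,1\}$ on $B_x\cup N(B_x)$ and $0$ elsewhere. The second part of (b) follows by following a path up to its first vertex outside $B_x$.

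If $B(x,2)$ meets $B(x',2)$ then $x'\in B(x,4)$. So each vertex lies in $B(x,2)$ for at most $M$ vertices $x\in V_0$, which gives (a). It also gives
$$\sum_{x\in V_0}\ \sum_{v\in B(x,2)}\omega(v)^2\leq C_0n.$$
Discard the at most $n/8$ vertices $x$ for which the inner sum exceeds $8C_0$.

Let $V_1$ be the set of $x\in V_0$ such that $B_x$ has more than $d+16dC_0$ neighbours in $H$. Each $B_x$ meets at most $M$ of the sets $B_{x'}$, so we can choose $N\geq|V_1|/M$ disjoint sets $B_x$ with $x\in V_1$. Contracting them gives $(d+16dC_0)N\leq d(N+|H|)$. Hence $|V_1|\leq MN\leq n/16$. Discard $V_1$ as well, and let $V'$ be what remains of $V_0$. Then $|V'|\geq n/4$. For $x\in V'$ we have $B_x\cup N(B_x)\subseteq B(x,2)\cup H$, so $\|\omega_x\|^2\leq C$.
\end{proof}

The next lemma is folklore. Put $\kappa:=d+4^d$.

\begin{lem}\label{Traces}
Let $G$ be $K_t$-minor-free, let $H\subseteq V(G)$, and let $Y_1,\dots,Y_N$ be disjoint connected subsets of $V(G)\setminus H$. Then there are at most $\kappa(|H|+1)$ distinct sets $N(Y_i)\cap H$.
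\end{lem}

\begin{proof}
Start with the edgeless graph $F$ on $H$. For each $i$ in turn, if $N(Y_i)\cap H$ is not a clique of $F$, add one of its missing edges. The final graph $F$ is a minor of $G$, so at most $d|H|$ indices add an edge. Every other set $N(Y_i)\cap H$ is a clique of $F$. As $F$ is $2d$-degenerate, it has at most $4^d|H|+1$ cliques, including the empty one.
\end{proof}

We now average over many scales. The same idea underlies Lee's extension~\cite{Lee} of the Benjamini--Schramm recurrence theorem to minor-closed classes. We use the Sunflower Lemma~\cite{ER} in this form: every sufficiently long sequence of sets of bounded size has a subsequence of prescribed length in which any two terms have the same intersection, called the \emph{kernel}.

\begin{lem}\label{ManyRegions}
For all $\eta>0$ and $m\geq t$ there is an integer $c$ with the following property. Every $K_t$-minor-free graph $G$ with more than $c$ vertices has a set $A$ with $|A|<t$, and $(\eta,C)$-regions $(Y_i,x_i,\omega_i)$ over $A$ for $1\leq i\leq m$, such that $Y_1,\dots,Y_m$ are disjoint and each has at most $c$ vertices.
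\end{lem}

\begin{proof}
Let $r:=\lceil2/\eta\rceil$. Choose $p$ so that any sequence of at least $p/8$ sets of size at most $4C/\eta^2$ contains a sunflower with $r+1$ terms. Let $M_1:=16C_0$. For $2\leq j\leq p$, let $M_j':=M_1+\dots+M_{j-1}$ and choose an integer
$$M_j\geq16pm\kappa\,(4C_0/\eta^2+1)(M_j')^2.$$
Let $c:=M_1+\dots+M_p$ and $n:=|V(G)|>c$. Apply Lemma~\ref{OneScale} with each $M_i$ to obtain $\omega^i$, $V_i'$, $B^i_x$ and $\omega^i_x$. Let $H_i:=\{v:\omega^i(v)>\eta/2\}$. Then $|H_i|\leq4C_0n/(\eta^2M_i)$, so for $j\geq2$,
\begin{equation}\label{FewHeavy}
m\kappa(|H_j|+1)\leq\frac{n}{16p(M_j')^2}.
\end{equation}

At least $n/8$ vertices lie in at least $p/8$ of the sets $V_i'$. Let $x$ be such a vertex. For each $i$ with $x\in V_i'$, the set $T_i:=\{v:\omega^i_x(v)>\eta/2\}$ is a subset of $H_i$ of size at most $4C/\eta^2$. Choose indices $i_1<\dots<i_r<j$ whose sets form a sunflower, and define
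$$\bar\omega_x:=\frac1r\sum_{l=1}^r\omega_x^{i_l},\qquad Y_x':=\bigcup_{l=1}^rB_x^{i_l}.$$
Then $\|\bar\omega_x\|^2\leq C$, and every path from $x$ to $V(G)\setminus Y'_x$ has $\bar\omega_x$-weight at least $1$. The kernel is contained in $H_j$. So a vertex $v\notin H_j$ lies in at most one $T_{i_l}$, and $\bar\omega_x(v)\leq\eta/2+1/r\leq\eta$.

Some index $j$ arises for at least $n/(8p)$ vertices $x$. By \eqref{FewHeavy}, at least $n/(16p)$ of them are outside $H_j$, and we consider only these. Let $Y_x$ be the vertex set of the component of $G[Y_x'\setminus H_j]$ containing $x$, and let $A_x:=N(Y_x)\cap H_j$. Redefine $\bar\omega_x$ to be $0$ on $H_j$. If a path in $G-A_x$ starts at $x$, then its first vertex outside $Y_x$ is outside $Y_x'\cup H_j$. Hence $(Y_x,x,\bar\omega_x)$ is an $(\eta,C)$-region over $A_x$.

Each $Y_x$ has at most $M_j'$ vertices, and each vertex is in at most $M_j'$ of these sets. So at least $n/(16p(M_j')^2)$ of them are pairwise disjoint. By \eqref{FewHeavy} and Lemma~\ref{Traces}, $m$ of these have the same set $A_x=:A$. Finally, $|A|<t$, since otherwise $G$ has a $K_{t,t}$ minor and thus a $K_t$ minor.
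\end{proof}

\paragraph{Heights.} Let $(Y,x,\omega)$ be an $(\eta,C)$-region over $A$. For $v$ in the component of $G-A$ containing $x$, let $h(v)$ be the least weight of an $xv$-path in $G-A$, and let
$$I(v):=[h(v)-\omega(v),\,h(v)].$$
For all other vertices, let $I(v):=\emptyset$. If $u$ and $v$ are adjacent vertices of this component, then $h(v)-\omega(v)\leq h(u)$ and $h(u)-\omega(u)\leq h(v)$, so $I(u)$ meets $I(v)$. Therefore $I(X):=\bigcup_{v\in X}I(v)$ is an interval whenever $X$ is a connected set in $G-A$. For $\eta\leq\tau<1$, the set
$$Y(\tau):=\{v:h(v)\leq\tau\}$$
is a connected subset of $Y$ containing $x$.

\section{Decorated Graphs}\label{Decorated}

A \emph{decoration} of a graph $G$ is a finite set $\EE$ of pairs $(e,W)$, where $e$ is a non-empty clique of $G$ and $W$ is a non-empty word. The \emph{expansion} $\widehat G$ is obtained from $G$ by adding, for each $(e,W)\in\EE$, $s$ new copies of $\St{W,s}$ complete to $e$. These copies form the \emph{gadget} of $(e,W)$. We call $(G,\EE)$ \emph{admissible} if $\widehat G$ is admissible. A colouring $\phi:V(G)\to\{1,\dots,k\}$ is \emph{valid} if
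$$|\phi(e)|+\rk(W)\leq k\qquad\text{for all }(e,W)\in\EE.$$
An induced subgraph of $G$ is decorated by the pairs whose cliques it contains.

Let $A$ and $Y$ be disjoint subsets of $V(G)$. Let $\widehat G[A,Y]$ be the subgraph of $\widehat G$ induced by $A\cup Y$ and the gadgets of those pairs $(e,W)$ with $e\subseteq A\cup Y$ and $e\cap Y\neq\emptyset$. For $B\subseteq A$ and a non-empty word $W$, say that $Y$ \emph{realises} $(B,W)$ if $\widehat G[A,Y]$ contains:
\begin{itemize}
\item disjoint connected sets $R_a$, for $a\in B$, with $R_a\cap A=\{a\}$; and
\item a model of $\St{W,s}$ that avoids $A$ and the sets $R_a$, in which every branch set is adjacent to every $R_a$.
\end{itemize}
The set $A$ will be clear from the context. Let $\Sigma(Y)$ be the set of pairs realised by $Y$. Enlarging $Y$ can only enlarge $\Sigma(Y)$. We will use two examples:
\begin{enumerate}
\item[(R1)] If $Y$ is connected, then it realises $(N(Y)\cap A,\wI)$.
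\item[(R2)] If $(e,W)\in\EE$, $e\subseteq A\cup Y$ and $e\cap Y\neq\emptyset$, then $Y$ realises $(e\cap A,\wI W)$.
\end{enumerate}
A colouring $\phi$ \emph{respects} $Y$ if $|\phi(B)|+\rk(W)\leq k$ for all $(B,W)\in\Sigma(Y)$. This depends only on the colours of the vertices in $A$.

The following lemma is proved in Section~\ref{Recolouring}.

\begin{lem}\label{Extend}
For every $\ell>0$ there is an $\eta\in(0,\ell)$ such that the following holds for all $c$. Let $(G,\EE)$ be admissible, let $|A|<t$, and let $(Y,x,\omega)$ be an $(\eta,C)$-region over $A$ with $|Y|\leq c$. Let $\ell\leq\tau<1-\ell$. Suppose that $G-Y(\tau)$ has a valid colouring with clustering $c$ that respects $Y(\tau+\ell)$. Then $G$ has a valid colouring with clustering $c$ that gives the same colours to $A$.
\end{lem}

\begin{proof}[Proof of Theorem~\ref{Upper}, assuming Lemma~\ref{Extend}]
Let $p:=2^{t+k}$ and $\ell:=1/(p+2)$, and take $\eta$ from Lemma~\ref{Extend}. Let $m':=p(s+t^2)$ and $m:=2^pm'$, and take $c$ from Lemma~\ref{ManyRegions}. We prove by induction on $|V(G)|$ that every admissible $(G,\EE)$ has a valid colouring with clustering $c$. The theorem is the case $\EE=\emptyset$.

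If $(e,W)\in\EE$, then $\widehat G$ contains $\St{\wI W,s}$, so $1+\rk(W)\leq k$. Thus a constant colouring is valid, which settles the case $|V(G)|\leq c$. Now assume that $|V(G)|>c$, and take $A$ and $m$ regions from Lemma~\ref{ManyRegions}.

By admissibility, every realised pair $(B,W)$ has $\rk(W)\leq k$. There are fewer than $p$ pairs with this property. So in each region the chain
$$\Sigma(Y_i(\ell))\subseteq\Sigma(Y_i(2\ell))\subseteq\dots\subseteq\Sigma(Y_i((p+1)\ell))$$
has two equal consecutive terms, say $\Sigma(Y_i(\tau_i))=\Sigma(Y_i(\tau_i+\ell))$. After renumbering, this set equals the same set $\Sigma$ for all $i\leq m'$. Call the non-empty sets $X_i:=Y_i(\tau_i)$, for $i\leq m'$, the \emph{holes}.

Obtain $(G',\EE')$ as follows. Delete the holes, and delete all pairs whose cliques meet a hole. Then, for each $(B,W)\in\Sigma$ with $B\neq\emptyset$, make $B$ a clique and add $(B,W)$ to the decoration.

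We claim that the expansion of $(G',\EE')$ is a minor of $\widehat G$. Allot $s+t^2$ holes to each $(B,W)\in\Sigma$, using no hole twice, and take a realisation of $(B,W)$ in each of them. These realisations are disjoint outside $A$. Apart from vertices of $A$, they use only deleted vertices and gadgets of deleted pairs. Contract each set $R_a$ into $a$. Now $s$ of the realisations give the gadget of $(B,W)$. Each of the others can supply one edge inside $B$, by contracting a branch set into an end of that edge. This proves the claim, so $(G',\EE')$ is admissible.

By induction, $(G',\EE')$ has a valid colouring with clustering $c$. This is a valid colouring of $G-(X_1\cup\dots\cup X_{m'})$ with clustering $c$, and it respects each $Y_i(\tau_i+\ell)$. Deleting the other holes does not affect the sets $Y_i(\tau)$ with $\tau<1$ or the pairs they realise. So we may apply Lemma~\ref{Extend} to $G-(X_{i+1}\cup\dots\cup X_{m'})$ for $i=1,\dots,m'$ in turn. This gives the desired colouring of $G$.
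\end{proof}

\section{Recolouring}\label{Recolouring}

This section proves Lemma~\ref{Extend}, and we keep its notation. Put
$$G_0:=G-Y(\tau),\qquad D:=Y(\tau+\ell)\setminus Y(\tau),\qquad \ell_0:=\ell/20,\qquad z_i:=\tau+i\ell_0 .$$
The value of $\eta$ is fixed in Section~\ref{Heavy}, and satisfies $\eta<\ell_0$. A vertex $v$ \emph{meets} an interval $J$ if $I(v)\cap J\neq\emptyset$. Every vertex meeting $[z_1,z_{19}]$ lies in $D$. A path $Q$ in $G-A$ \emph{crosses} $J$ if $J\subseteq I(Q)$. In that case, a shortest path in $G[V(Q)]$ between vertices meeting the two ends of $J$ is an induced path that crosses $J$, and all its vertices meet $J$. We write $|J|$ for the length of $J$.

\subsection{Witnesses}

Given a colouring of $G_0$, a \emph{cluster} is the vertex set of a component of the subgraph induced by one colour. The \emph{span} of a cluster $K$ is $|I(K)|$ if $K\subseteq D$, and is $\infty$ otherwise. Give each vertex of $G_0$ the span of its cluster, and list these values in non-increasing order. Among all valid colourings of $G_0$ with clustering $c$ that agree with the given colouring outside $D$, let $\phi$ be one whose list is lexicographically least. Note that $\phi$ respects $Y(\tau+\ell)$.

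The next definition describes the two obstacles to changing the colour of a vertex $v\in D$. For $0<\sigma\leq\lambda$, let $Z_\sigma(v)$ consist of $v$ and all clusters of span less than $\sigma$ that contain a neighbour of $v$. A \emph{$(\lambda,\sigma)$-witness} at $v$ is one of the following.
\begin{description}
\item[Type 1.] For each colour $\gamma\neq\phi(v)$, a vertex $u_\gamma$ of colour $\gamma$ with a neighbour in $Z_\sigma(v)$. Here we put $Z:=Z_\sigma(v)$ and let $W$ be the empty word.
\item[Type 2.] A pair $(e,W)\in\EE$ with $v\in e\subseteq V(G_0)$, a vertex $y\in e\setminus\{v\}$ of colour $\phi(v)$, and $k-\rk(W)-1$ vertices $u_\gamma\in e$ of distinct colours $\gamma\neq\phi(v)$. Here we put $Z:=\{v\}$.
\end{description}
In both types, each $u_\gamma$ is required to lie in a cluster of span at least $\lambda$. The vertices $u_\gamma$ are the \emph{anchors}. There are always $k-\rk(W)-1$ of them, and each has a neighbour in $Z$. Witnesses of type~2 do not depend on $\sigma$.

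\begin{lem}\label{Witness}
Let $v\in D$ and $0<\mu\leq\lambda$. Suppose that $\omega(v)\leq\mu$ and the cluster of $v$ has span at least $5\lambda$. Then $v$ has a $(\lambda,\mu)$-witness of type~1 or a $(\mu,\mu)$-witness of type~2.
\end{lem}

\begin{proof}
Suppose not, and let $Z:=Z_\mu(v)$. There is a colour $\gamma\neq\phi(v)$ such that every cluster of colour $\gamma$ adjacent to $Z$ has span less than $\lambda$. Recolour $Z$ with $\gamma$.

Consider $(e,W)\in\EE$ with $e\subseteq V(G_0)$. Since $e$ is a clique, each of its colour classes lies in one cluster. If $v\notin e$, then each class is recoloured entirely or not at all, so the number of colours on $e$ does not increase. If $v\in e$, then all vertices of $e\setminus Z$ lie in clusters of span at least $\mu$. If $|\phi(e\setminus Z)|=k-\rk(W)$, then $\phi(v)$ occurs on $e\setminus Z$ because $\phi$ is valid, and we have a witness of type~2. So $|\phi(e\setminus Z)|<k-\rk(W)$. Hence the new colouring is valid.

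The new cluster containing $Z$ consists of $Z$ and the clusters of colour $\gamma$ adjacent to $Z$. It lies in $D$, so it has at most $c$ vertices, and its span is less than $\omega(v)+2\mu+2\lambda\leq5\lambda$. Every other new cluster is contained in an old one. So any value in the list that increases ends up below $5\lambda$, while the value of $v$ drops from at least $5\lambda$ to below $5\lambda$. This contradicts the choice of $\phi$.
\end{proof}

\subsection{Finding the Minor}

We will show that a long monochromatic path forces more and more disjoint monochromatic paths across shorter and shorter intervals. The following structure keeps track of this process.

Let $J\subseteq[z_1,z_{19}]$ be a closed interval of positive length, and let $U$ be a set of vertices that meet $J$. Let $U^+$ be the set of vertices that meet $J$ and either lie in $U$ or have a neighbour in $U$. A \emph{$\theta$-frame} $(J,U,\mathcal B,\mathcal L)$ satisfies the following:
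\begin{enumerate}
\item[(F1)] $\mathcal B$ is a set of disjoint monochromatic paths in $G[D\setminus U]$, called \emph{barriers}, that together contain $U^+\setminus U$.
\item[(F2)] Every vertex in $U^+$ has weight at most $\theta|J|$.
\item[(F3)] $\mathcal L$ is a set of $n$ disjoint monochromatic induced paths in $G[U]$ that cross $J$, called \emph{legs}, where $n\geq|\mathcal B|$ and $n\geq(\ell_0/|J|)^3$.
\end{enumerate}
A barrier may be a single vertex. Orient each leg $L$ arbitrarily. For $v\in V(L)$, consider the points $z$ in the middle third of $J$ for which $v$ is the first vertex of $L$ with $z\in I(v)$. Let $\nu(v)$ be the Lebesgue measure of this set of points, divided by $|J|$. We regard $\nu$ as a measure on $V(L)$, with total $1/3$. By (F2),
\begin{equation}\label{Measure}
\text{the vertices of $L$ meeting an interval of length $\varepsilon|J|$ have measure at most }\varepsilon+2\theta.
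\end{equation}
Put $g:=4d+1$ and $\alpha:=32g^3$.

\begin{lem}\label{Growth}
For each $\lambda\in(0,1/5]$ there is a number $\sigma=\sigma(\lambda)\in(0,\lambda)$, depending only on $\lambda$, $k$ and $s$, with the following property. Let $(J,U,\mathcal B,\mathcal L)$ be a $\theta$-frame with $n$ legs, where $\theta\leq\sigma$. Suppose that on each of at least $n/2$ legs, the vertices having a $(\lambda|J|,\sigma|J|)$-witness have measure at least $1/6$. Then for some positive integer $q\leq1/\sigma$, some subinterval of $J$ of length $|J|/q$ is crossed by $\alpha q^3n$ disjoint monochromatic paths in $G[U]$.
\end{lem}

\begin{proof}
Let $N_0:=2^{k+1}(t+1)^{k+1}$ and $\rho_0:=1/(8N_0)$. For $i=1,\dots,k+1$ in turn, choose an integer $q_i\geq\max\{2/\lambda,\,20(s+1)^k/\rho_{i-1}\}$ and put
$$b_i:=2(k+1)d\,(2+t+\alpha q_i^4),\qquad \rho_i:=\frac{\rho_{i-1}}{2(b_i+q_i)}.$$
Choose $\sigma>0$ so that $\sigma\leq1/q_i$ for all $i$, and
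$$12(k+1)d\,\sigma\leq\tfrac1{24},\qquad 7(s+2)(s+1)^k\sigma<\rho_{k+1}.$$
Rescale so that $J=[0,1]$, and suppose that the conclusion fails. We will show that $Y(\tau+\ell)$ realises a pair $(B,W^*)$ with $|\phi(B)|+\rk(W^*)=k+1$. This is impossible, since $\phi$ respects $Y(\tau+\ell)$.

\medskip\noindent\emph{Step 1: Cells and blocks.}
Call a vertex \emph{eligible} if it lies in $A$, or if it lies in $U^+$, meets $[\frac14,\frac34]$ and belongs to a cluster of span at least $\lambda$.

Fix a colour $\gamma$ and let $q:=q_\gamma$. By Menger's Theorem, there is a set $X_\gamma\subseteq U$ of at most $\alpha q^4n$ vertices of colour $\gamma$ that meets every path of colour $\gamma$ in $G[U]$ crossing one of the intervals $[\frac{i-1}q,\frac iq]$ with $1\leq i\leq q$. The \emph{spines} of colour $\gamma$ are the barriers of colour $\gamma$ and the single vertices of colour $\gamma$ in $X_\gamma\cup A$. They are disjoint, and there are at most $(1+t+\alpha q^4)n$ of them.

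Consider the subgraph induced by the vertices of colour $\gamma$ in $U\setminus X_\gamma$, and let $Q$ be a component that contains an eligible vertex. The interval $I(Q)$ meets $[\frac14,\frac34]$ and contains none of the $q$ intervals above. So $I(Q)\subseteq[0,1]$ and $|I(Q)|<2/q\leq\lambda$. Hence $Q$ is not a whole cluster, and it has a neighbour $r\notin Q$ of colour $\gamma$. Since $r\in A\cup U^+$, it follows from (F1) that $r$ lies on a spine. Assign $Q$ to one such vertex $r$.

The \emph{cell} of a spine vertex $r$ consists of $r$ and the components assigned to it. The \emph{block} of a spine is the union of the cells of its vertices. Discard the blocks that contain no eligible vertex. The remaining blocks of colour $\gamma$ are disjoint and connected, they contain all eligible vertices of colour $\gamma$, and each lies in a cluster of span at least $\lambda$. If $r\notin A$ and the cell of $r$ contains an eligible vertex, then $r\in U^+$, so the interval of this cell has length at most $4/q+\sigma$.

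\medskip\noindent\emph{Step 2: Choosing a leg.}
Call a cluster \emph{short} if its span is less than $\sigma$. Short clusters are disjoint from all legs and blocks. A short cluster is \emph{exceptional} if it contains a barrier, so there are at most $n$ exceptional clusters. Call a vertex $v$ on a leg \emph{useful} if $\nu(v)>0$, it has a $(\lambda,\sigma)$-witness, and it is adjacent to no exceptional cluster.

Fix a witness at each useful vertex $v$. Since $v$ meets $[\frac13,\frac23]$, we have $I(Z)\subseteq[\frac14,\frac34]$. The short clusters in $Z$ meet no barrier, so $Z\subseteq U$ by (F1). Hence all the anchors are eligible. For each short cluster $K$ and colour $\gamma$, fix an eligible neighbour $u(K,\gamma)$ of $K$ with colour $\gamma$, if there is one. We may assume that each anchor $u_\gamma$ is either a neighbour of $v$ or equals $u(K,\gamma)$ for a short cluster $K\subseteq Z$.

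A leg \emph{uses} a block if the block contains an anchor of one of its useful vertices. Fix $\gamma$. Contract each leg whose colour is not $\gamma$. Contract each block of colour $\gamma$ together with the short clusters $K$ for which it contains $u(K,\gamma)$. In the resulting minor of $G$, each leg is adjacent to every block of colour $\gamma$ that it uses. So the number of such leg--block pairs is at most
$$d(2+t+\alpha q_\gamma^4)n=\frac{b_\gamma n}{2(k+1)}.$$
Similarly, there are at most $2dn$ adjacent pairs formed by a leg and an exceptional cluster. Hence fewer than $n/2$ legs use more than $b_\gamma$ blocks of some colour $\gamma$ or are adjacent to more than $4(k+1)d$ exceptional clusters. Fix a leg $L$ that does neither, and on which the vertices with a witness have measure at least $1/6$. By \eqref{Measure}, the useful vertices of $L$ have measure at least $\frac16-4(k+1)d\cdot3\sigma\geq\frac18$.

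The \emph{pattern} of a useful vertex records:
\begin{itemize}
\item the word $W$, which determines the type of the witness;
\item for each colour, whether there is an anchor of that colour and, if it lies in the cell of some $a\in A$, the vertex $a$;
\item for type 2, whether $y\in V(L)$, or $y\notin V(L)\cup A$, or $y\in A$, and in the last case the vertex $y$.
\end{itemize}
There are at most $N_0$ patterns. So some set $\Omega$ of useful vertices of $L$ with a common pattern has $\nu(\Omega)\geq\rho_0$. For this pattern, let $B_0$ be the set of vertices in $A$ whose cells contain anchors, and let $\gamma_1<\dots<\gamma_j$ be the colours of the other anchors, where $j\geq0$. The vertices in $B_0$ have distinct colours, none equal to the colour of $L$, and
\begin{equation}\label{Count}
|B_0|+j+\rk(W)=k-1.
\end{equation}
Write $u_\gamma(v)$ for the anchor of colour $\gamma$ at $v\in\Omega$. To treat $L$ in the same way as the blocks, put $\gamma_{j+1}:=k+1$ and $u_{k+1}(v):=v$.

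\medskip\noindent\emph{Step 3: A tree of pieces.}
For $\gamma\in\{\gamma_1,\dots,\gamma_{j+1}\}$, the \emph{$\gamma$-load} of a set $\Pi$ is $\nu\{v\in\Omega:u_\gamma(v)\in\Pi\}$. First let $\gamma\leq k$. The interval of an anchor outside $A$ is within distance $\sigma$ of $I(v)$. So by \eqref{Measure}, each cell has $\gamma$-load at most $4/q_\gamma+5\sigma\leq9/q_\gamma$. For each block of positive $\gamma$-load, walk along its spine and group consecutive cells, closing a group as soon as its load reaches $1/q_\gamma$. Call the groups \emph{$\gamma$-pieces}. For $\gamma=k+1$, divide $L$ into subpaths in the same way. In both cases we obtain at most $b_\gamma+q_\gamma$ disjoint connected $\gamma$-pieces, each of $\gamma$-load at most $10/q_\gamma$, that together contain $u_\gamma(v)$ for all $v\in\Omega$.

Let $T$ be the complete $(s+1)$-ary rooted tree with levels $1,\dots,j+1$. We assign distinct pieces to the nodes of $T$, level by level. A node $w$ at level $i$ receives a $\gamma_i$-piece $\Pi_w$ such that the set
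$$\Omega_w:=\{v\in\Omega_{w^-}:u_{\gamma_i}(v)\in\Pi_w\}$$
has measure at least $\rho_{\gamma_i}$. Here $w^-$ is the parent of $w$, and $\Omega_{w^-}$ means $\Omega$ if $w$ is the root. To see that this is possible, write $\gamma:=\gamma_i$. We have $\nu(\Omega_{w^-})\geq\rho_{\gamma-1}$, while the $\gamma$-pieces already assigned have total load at most $10(s+1)^k/q_\gamma\leq\rho_{\gamma-1}/2$. So some unassigned $\gamma$-piece accounts for measure at least $\rho_{\gamma-1}/(2(b_\gamma+q_\gamma))=\rho_\gamma$.

For each leaf $w$, choose $s+2$ vertices in $\Omega_w$, so that the intervals of all the chosen vertices are pairwise at distance more than $2\sigma$. This can be done greedily, since by \eqref{Measure} each choice excludes measure at most $7\sigma$. The sets $Z$ of the chosen vertices are then disjoint. For type 2, the cliques $e$ of the chosen vertices lie in $A\cup U^+$ and are disjoint outside $A$; in particular, they have distinct gadgets.

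\medskip\noindent\emph{Step 4: The model.}
For $a\in B_0$, let $R_a$ be the cell of $a$. For a leaf $w$, let $\Lambda_w$ consist of these sets $R_a$ and the pieces of the proper ancestors of $w$. Each member of $\Lambda_w$ contains an anchor of every vertex chosen for $w$.

Let $T'$ be a complete $s$-ary subtree of $T$ with the same root and the same number of levels. As in~\cite[Lemma~9]{NSSW}, we use the spare children to create edges. For each non-leaf node $w$ of $T'$, take a leaf $w^*$ of $T$ in the subtree rooted at the child of $w$ outside $T'$. Add to $\Pi_w$ the set $Z$ of a vertex chosen for $w^*$. The leaves $w^*$ are distinct and lie outside $T'$, so the enlarged pieces are disjoint from each other and from the pieces of the leaves of $T'$. The enlarged piece of $w$ is connected, and it is adjacent to every $R_a$ and to the piece of every proper ancestor of $w$.

For each leaf $w$ of $T'$, we now build a model of $\St{W'W,s}$ in which every branch set is adjacent to every member of $\Lambda_w$. The word $W'$ depends only on the pattern, and there are four cases.
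\begin{enumerate}
\item[(i)] \emph{Type 1.} Split the path $\Pi_w$ into $s+1$ subpaths, each containing a chosen vertex, and add to each subpath the set $Z$ of such a vertex. Here $W$ is empty and $W':=\wP$.
\item[(ii)] \emph{Type 2, with $y\in V(L)$.} Ignore the first and last chosen vertices on $\Pi_w$. Since $L$ is induced, the other $s$ chosen vertices $v$ give $s$ distinct edges $vy$ of $\Pi_w$. Deleting these edges leaves $s+1$ subpaths, each meeting one of the corresponding cliques $e$. These subpaths and the $s$ gadgets give the model, with $W':=\wP$.
\item[(iii)] \emph{Type 2, with $y\notin V(L)\cup A$.} Take $\Pi_w$ as one branch set. For $s$ of the chosen vertices, take $\{y\}$ as a branch set, together with the gadget of $(e,W)$. Each such $y$ has the colour of $L$ and is not on $L$, so it lies in no set used so far. Here $W':=\wI\wI$.
\item[(iv)] \emph{Type 2, with $y\in A$.} Take one chosen vertex and its gadget. Here $W':=\wI$.
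\end{enumerate}
In cases (i)--(iii), let $B:=B_0$. In case (iv), let $B:=B_0\cup\{y\}$ and $R_y:=\{y\}$. In that case $y$ is adjacent to every branch set, since each enlarged piece contains a chosen vertex.

The enlarged pieces and the models at the leaves together form a model of $\St{W^*,s}$, where $W^*:=\wI^jW'W$. With the sets $R_a$, this shows that $Y(\tau+\ell)$ realises $(B,W^*)$. In every case $|\phi(B)|+\rk(W')=|B_0|+2$. So \eqref{Count} gives $|\phi(B)|+\rk(W^*)=k+1$, the desired contradiction.
\end{proof}

\subsection{Avoiding Heavy Vertices}\label{Heavy}

Define
$$\mu:=\sigma(1/5),\qquad\theta:=\frac{\sigma(\mu)}{3g},\qquad\eta:=\min\Big\{\theta\ell_0,\ \frac{(\theta\ell_0)^3}{C}\Big\}.$$
On passing to a shorter interval, condition (F2) may fail. The next proof restores it by adding barriers.

\begin{lem}\label{NoCrossing}
No monochromatic path in $G_0-A$ crosses a subinterval of $[z_1,z_{19}]$ of length $\ell_0$.
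\end{lem}

\begin{proof}
Suppose that such an interval is crossed. This gives a $\theta$-frame with one leg and no barriers, in which $U$ is the set of all vertices meeting the interval. Since $G$ is finite, there is a $\theta$-frame $(J,U,\mathcal B,\mathcal L)$ with the largest possible number $n$ of legs.

By Lemma~\ref{Witness}, every vertex on a leg has a $(|J|/5,\mu|J|)$-witness or a $(\mu|J|,\sigma(\mu)|J|)$-witness. On each leg, one of these two kinds accounts for measure at least $1/6$, and the same kind does so on at least half the legs. Apply Lemma~\ref{Growth} with $\lambda=1/5$ or $\lambda=\mu$. We obtain an integer $q\leq1/\sigma(\mu)$ and an interval $J'\subseteq J$ of length $|J|/q$ that is crossed by $4n'$ disjoint monochromatic paths in $G[U]$, where $n':=(2gq)^3n$.

Let $\xi:=|J|/(2gq)$. Choose closed intervals $J_1,\dots,J_g\subseteq J'$ of length $\xi$, pairwise at distance at least $\xi$. Since $\theta|J|<\xi$, each vertex of $U^+$ meets at most one of them. Call a vertex of $U^+$ \emph{heavy} if its weight exceeds $\theta\xi$, and let $H$ be the set of heavy vertices. Since $\sum_v\omega(v)^3\leq C\eta$, condition (F3) gives
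\begin{equation}\label{HeavyCount}
|H|\leq\frac{C\eta}{(\theta\xi)^3}\leq\Big(\frac{\ell_0}{\xi}\Big)^3\leq n'.
\end{equation}
So we can choose $3n'$ of our paths that avoid $H$. Obtain $\Gamma$ from $G[U\cup H]$ by contracting each of these paths to a vertex, called a \emph{terminal}. Let $\Gamma_i$ be the subgraph of $\Gamma$ induced by the terminals and those other vertices that meet $J_i$ and are not heavy. Let $N_i$ be the set of vertices of $\Gamma_i$ adjacent in $\Gamma$ to a heavy vertex that meets $J_i$.

Suppose that every $\Gamma_i$ contains $n'$ disjoint paths from the terminals to $N_i$. We may assume that each path contains only one terminal. Paths for different values of $i$ share only terminals, and lead to different heavy vertices. Contracting each path into its terminal gives a minor of $G$ on the terminals and $H$. It has at most $4n'$ vertices and at least $gn'>4dn'$ edges, which is impossible.

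By Menger's Theorem, for some $i$ there is a set $X$ of fewer than $n'$ vertices of $\Gamma_i$ that meets every path in $\Gamma_i$ from the terminals to $N_i$. Let $\Gamma'$ be the union of the components of $\Gamma_i-X$ that contain a terminal. Then $\Gamma'$ avoids $N_i$. Let $U'$ be the set of vertices of $G$ that meet $J_i$ and either belong to $\Gamma'$ or were contracted into a vertex of $\Gamma'$. Let $\mathcal B'$ consist of $\mathcal B$ and the paths and single vertices of $G[U]$ represented by $X$.

Consider a vertex $u$ that meets $J_i$ and has a neighbour in $U'$. Then $u\in U^+$, and $u$ is not heavy because $\Gamma'$ avoids $N_i$. If $u\notin U$, then $u$ lies on a member of $\mathcal B$. If $u\in U$, then $u$ is represented in $\Gamma_i$ by a vertex of $\Gamma'$ or of $X$. Also, no vertex of $U'$ is heavy. So $J_i$, $U'$ and $\mathcal B'$ satisfy (F1) and (F2).

At least $2n'$ terminals lie outside $X$. They give $2n'$ disjoint monochromatic induced paths in $G[U']$ that cross $J_i$. We have $|\mathcal B'|\leq n+n'\leq2n'$, so (F3) holds by \eqref{HeavyCount}. This is a $\theta$-frame with more than $n$ legs, a contradiction.
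\end{proof}

\subsection{Finding the Colouring}

A \emph{fragment} is the vertex set of a component of the subgraph of $G_0-A$ induced by one colour. By Lemma~\ref{NoCrossing},
\begin{equation}\label{Fragments}
\text{if $F$ is a fragment and $I(F)$ meets $[z_2,z_{18}]$, then $|I(F)|<\ell_0$ and $F\subseteq D$.}
\end{equation}

\begin{lem}\label{NoApex}
No vertex meeting $[z_5,z_{15}]$ lies in the same cluster as a vertex of $A$.
\end{lem}

\begin{proof}
Suppose that $v$ is such a vertex. Its cluster has infinite span, so by Lemma~\ref{Witness} it has an $(\ell_0,\ell_0)$-witness. For each anchor $a\in A$, let $R_a:=\{a\}$. Every other anchor meets $[z_3,z_{17}]$, so its fragment $F$ satisfies the conclusion of \eqref{Fragments}. Since the anchor's cluster has span at least $\ell_0$, the set $F$ has a neighbour $a\in A$ of the same colour. Let $R_a:=F\cup\{a\}$.

We need one more such set, of colour $\phi(v)$. For type 1, take a shortest monochromatic path from $v$ to $A$. Let $a$ be its end in $A$, and let $R_a$ be this path without $v$. For type 2, take a shortest monochromatic path from $\{v,y\}$ to $A$. Let $a$ be its end in $A$, and let $R_a$ be the whole path. Exactly one of $v$ and $y$ is not on this path, and that vertex is not in $A$; call it $v'$. In both types, $R_a\setminus\{a\}$ is contained in the fragment of $v$, and thus in $D$.

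Let $B$ be the set of all the vertices $a$ obtained, so $|\phi(B)|=k-\rk(W)$. For type 1, the single branch set $Z$ shows that $Y(\tau+\ell)$ realises $(B,\wI)$. For type 2, the vertex $v'$ and the gadget of $(e,W)$ show that it realises $(B,\wI W)$. Either way, this contradicts the fact that $\phi$ respects $Y(\tau+\ell)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{Extend}]
Write $Y^*:=Y(\tau+\ell)$. By (R1), some colour $\gamma$ does not occur on $N(Y^*)\cap A$. Let $X$ be the union of $Y(\tau)$ and all fragments $F$ such that $I(F)$ meets $[0,z_{10}]$. By \eqref{Fragments}, $I(X)\subseteq[0,z_{11}]$. Give every vertex of $X$ the colour $\gamma$, and keep the colouring $\phi$ elsewhere.

By \eqref{Fragments}, every fragment adjacent to $X$ has its interval in $[0,z_{12}]$, so it lies in $Y^*$. No vertex of $A$ with colour $\gamma$ has a neighbour in $Y^*$. Hence every new monochromatic component that meets $X$ lies in $Y^*$, and has at most $c$ vertices. Every other monochromatic component is contained in a cluster of $\phi$. So the new colouring has clustering $c$.

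It remains to check validity for a pair $(e,W)\in\EE$ with $e\cap X\neq\emptyset$. If $e\subseteq A\cup X$, then (R2) gives $|\phi(e\cap A)|+1+\rk(W)\leq k$, which suffices. Otherwise $e$ contains a vertex $u\notin A\cup X$. As $u$ has a neighbour in $X$, we have $I(u)\subseteq[z_{10},z_{12}]$. So every vertex of $e\setminus A$ meets $[z_{10},z_{12}]$, and in particular $e\subseteq V(G_0)$. By Lemma~\ref{NoApex}, no colour of $\phi$ occurs on both $e\cap A$ and $e\setminus A$. Thus each colour class of $\phi$ on $e$ lies in $A$ or in a single fragment, and is recoloured entirely or not at all. The number of colours on $e$ therefore does not increase.
\end{proof}

This completes the proof of Theorem~\ref{Upper}, and hence of Theorems~\ref{TreeDepth} and~\ref{Main}.

\section{Open Problems}

The clustering given by our proof is enormous, and we have not tried to reduce it. Can it be taken to be polynomial in $|V(H)|$ in Theorem~\ref{TreeDepth}, for fixed $\ctd(H)$? Also, our recolouring steps give one colour to many vertices at once, so they do not apply to list colouring. For that setting, Dvo\v{r}\'ak and Norin~\cite{DN} conjectured a different characterisation, which we do not address.

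\end{document}
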